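\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sB}{\mathsf B}
\newcommand{\sD}{\mathsf D}
\newcommand{\sU}{\mathsf U}
\newcommand{\sS}{\mathsf S}
\newcommand{\one}{\mathbf 1}
\newcommand{\lex}{\mathrm{lex}}
\DeclareMathOperator{\Hom}{Hom}
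\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Decomposition numbers on towers of classical groups]{Runner removal and decomposition numbers on towers of finite classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the decomposition matrices of different towers of finite classical groups at unitary primes, in large non-defining characteristic $\ell$. If $q$ has order $2f$ modulo $\ell$ with $f$ odd, the decomposition matrix of every unipotent block of $\Sp_{2n}(q)$ or $\SO_{2n+1}(q)$ is an explicit submatrix of that of a unitary group. Conversely, the matrix of every unipotent block of a unitary group at a unitary prime is an explicit submatrix of that of a symplectic group. We also prove a runner removal theorem for unitary groups. The rank and the weight are arbitrary. The proofs combine categorical actions with a derived form of Ennola duality.
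\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The finite classical groups come in towers, such as
\[
\cdots\subset\GU_{n-2}(q)\subset\GU_n(q)\subset\cdots,
\qquad
\cdots\subset\Sp_{2n-2}(q)\subset\Sp_{2n}(q)\subset\cdots.
\]
Harish-Chandra induction along a tower gives a categorical action of a Kac--Moody algebra on representations in characteristic $\ell\nmid q(q-1)$. This was shown by Chuang and Rouquier for general linear groups \cite{CR08} and by Dudas, Varagnolo and Vasserot for unipotent representations of other classical groups \cite{DVV17,DVV19}. Huang, Li and Shen recently treated the full representation categories of all classical towers \cite{HLS26}.

These actions describe blocks and branching. The main open problem in the subject is to find the irreducible Brauer characters, that is, the decomposition numbers of the unipotent characters. Let $d$ be the order of $q$ modulo $\ell$, and let $e$ be the order of $-q$. The prime $\ell$ is called \emph{unitary} for $\GU_n(q)$ if $e$ is odd, and for $\Sp_{2n}(q)$ and $\SO_{2n+1}(q)$ if $d$ is even. Otherwise it is \emph{linear}. The following is known.
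\begin{itemize}
\item Dipper and James expressed the decomposition numbers of $\GL_n(q)$ through $q$-Schur algebras \cite{DJ89}. In large characteristic, the runner removal theorems of James--Mathas \cite{JM02} and Fayers \cite{Fay07} equate these numbers for different values of $d$. See \cite{CM10,Del23} for categorical and higher level versions.
\item Gruber and Hiss reduced the other classical groups to $\GL_n$ at linear primes \cite{GH97}.
\item At unitary primes there are tables in small rank \cite{DM15,DM20} and formulas for special blocks and series \cite{DN21,DN23}. Dudas and Rouquier have proposed a conjectural approach through Hilbert schemes; see \cite{Rou22}.
\item Eteve proved that, for $\ell$ large in terms of the type of the group, the unipotent decomposition matrix depends only on the root of unity corresponding to $q$ modulo $\ell$ \cite{Ete26a}.
\end{itemize}
In this paper we prove a counterpart of the Gruber--Hiss theorem at unitary primes. The unitary groups take the place of the general linear groups.

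A \emph{$\beta$-set} $\beta=\{\beta_1>\dots>\beta_r\}\subset\N$ represents the partition with parts $\beta_i-(r-i)$. A \emph{symbol} is a pair $\Lambda=(X,Y)$ of finite subsets of $\N$ with an odd number $r=|X|+|Y|$ of entries. Its rank is $\sum X+\sum Y-(r-1)^2/4$. \emph{Throughout, $\chi_\beta$ and $\chi_\Lambda$ denote the Alvis--Curtis duals of the unipotent characters usually given these labels.} Thus the partition $(n)$ labels the Steinberg character. By unitriangularity \cite{BDT20}, the same labels index the irreducible Brauer characters $\varphi$ of the unipotent blocks. For large $\ell$, put
\[
\sU_e(\beta,\beta')=[\chi_\beta:\varphi_{\beta'}]\ \text{ in }\GU_n(q),
\qquad
\sS_d(\Lambda,\Lambda')=[\chi_\Lambda:\varphi_{\Lambda'}]\ \text{ in }\SO_{2n+1}(q).
\]
The group $\Sp_{2n}(q)$ gives the same numbers $\sS_d$ (Remark~\ref{rem:Sp}). The identities below hold for all roots of unity of the indicated orders, so the notation records only the order.

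For an integer $z$ let $\bar z\in\{0,1\}$ be its parity. Define
\[
\gamma(X,Y)=\{3x+\bar x\mid x\in X\}\cup\{3y+1-\bar y\mid y\in Y\},
\qquad
\Lambda_\beta=(\beta\cap2\Z,\ \beta\setminus2\Z).
\]
Our first main result identifies the decomposition problems of the two towers.

\begin{theorem}\label{thmA}
Let $f\ge1$ be odd.
\begin{enumerate}
\item Let $\Lambda=(X,Y)$ and $\Lambda'=(X',Y')$ be symbols of rank $n$, both with $r\ge2n+1$ entries, and with $|X|\equiv|X'|\pmod2$. If they lie in the same block for $d=2f$, then
\[
\sS_{2f}(\Lambda,\Lambda')=\sU_{3f}\bigl(\gamma(\Lambda),\gamma(\Lambda')\bigr).
\]
\item Let $\beta,\beta'$ be $\beta$-sets of partitions of $n$, both of odd size $r\ge n$. If they lie in the same block for $e=f$, then
\[
\sU_f(\beta,\beta')=\sS_{2f}(\Lambda_\beta,\Lambda_{\beta'}).
\]
\end{enumerate}
\end{theorem}

The conditions on $r$ and $|X|$ are only normalizations, since one may shift a label or exchange the rows of a symbol. Each part therefore covers the whole unipotent decomposition matrix of every block on its left-hand side.

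\begin{example}
For large $\ell$ dividing $q+1$, the Steinberg character of $\Sp_4(q)$ contains the reduction of $\theta_{10}$ twice \cite{OW98}. The symbols are $(\{0,1,4\},\{0,1\})$ and $(\{0\},\{0,1,2,3\})$, and $\gamma$ sends them to the partitions $(8,1^2)$ and $(5,4,1)$. In the usual labelling, the character $(3,1^7)$ of $\GU_{10}(q)$ therefore contains the Brauer character $(3,2^3,1)$ twice for large $\ell$ dividing $q^2-q+1$.
\end{example}

Our second main result compares different unitary primes. For a tuple $c=(c_0,\dots,c_{e-1})$ of integers, put
\[
|c|=\sum_jc_j,\qquad
\iota_c(b)=\sum_{j=0}^{e-1}c_j\Bigl\lfloor\frac{b+j}{e}\Bigr\rfloor.
\]
For $c=\one=(1,\dots,1)$ the map $\iota_c$ is the identity. If all $c_j$ are positive, it inserts $c_j-1$ empty runners into the corresponding gap of the $e$-runner abacus.

\begin{theorem}\label{thmB}
Let $\beta,\beta'$ be $\beta$-sets of partitions of $n$, both of size $r\ge n$, in the same block for $e$. If all $c_j$ are positive and odd, then
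\[
\sU_e(\beta,\beta')=\sU_{|c|}(\iota_c\beta,\iota_c\beta').
\]
\end{theorem}

Because of our labelling, this is the analogue of Fayers's theorem on full runners. It shows that every block matrix which occurs for $e$ occurs again, as a submatrix, for $e+2,e+4,\dots$.

These theorems are reductions, and they do not give a closed formula for $\sU_e$. We do not treat $\sS_d$ for $4\mid d$, nor the even orthogonal groups. The lower bound on $\ell$ is not explicit.

The proofs use the perverse equivalences of Chuang and Rouquier \cite{CR17}. A block of $\GL_n$ has a lattice $\Z^e$ of natural perversity functions, with one generator for each gap of the abacus. We show that the decomposition matrix obtained by tilting depends only on the class of the perversity modulo $2$. Unitary groups realize the class $(1,1,\dots,1)$, and symplectic groups realize $(0,1,\dots,0,1)$.

Several ingredients come from elsewhere. Comparison through RoCK blocks follows Chuang--Kessar \cite{CK02}, Turner \cite{Tur02} and Livesey \cite{Liv15}. Letting the exceptional multiplicity tend to infinity is the degeneration method of Craven, Dudas and Rouquier described in \cite{Rou22}. Our form of Ennola duality rests on Eteve's trace model \cite{Ete24,Ete26a}, and its square is a version of the translation by the full twist of Bonnaf\'e--Dudas--Rouquier \cite{BDR20}.

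The paper is organized as follows. Section~\ref{sec:tilts} sets up perverse tilts and proves a stability result for them. Section~\ref{sec:linear} compares blocks at linear primes by means of categorical actions. Section~\ref{sec:ennola} realizes Ennola duality as a tilt. Section~\ref{sec:proofs} proves the two theorems.

\section{Perverse tilts}\label{sec:tilts}

Throughout, $\ell$ is odd, $k=\overline{\mathbb F}_\ell$, $\cO$ is the ring of Witt vectors of $k$, and $K$ is its field of fractions.

\subsection{Families and tilts}

Consider a Krull--Schmidt triangulated category whose morphism groups are finitely generated over a complete noetherian local ring. A \emph{family} is a finite collection $T=(T_i)_{i\in I}$ of pairwise non-isomorphic indecomposable objects with $\Hom(T_i,T_j[s])=0$ for all $s>0$. Angle brackets denote thick subcategories.

\begin{definition}
Let $<$ be a total order on $I$ and let $p:I\to\Z$. A family $T'=(T'_i)_{i\in I}$ is a \emph{$(<,p)$-tilt} of $T$ if, for each $i$, we have $T'_i\in\langle T_j\mid j\ge i\rangle$, and $T_i'\cong T_i[p(i)]$ modulo $\langle T_j\mid j>i\rangle$.
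\end{definition}

\begin{lemma}\label{lem:tilt}
The $(<,p)$-tilt exists and is unique up to isomorphism. Tilting by $(<,p)$ and then by $(<,p')$ is tilting by $(<,p+p')$.
\end{lemma}

\begin{proof}
For any tilt, descending induction gives $\langle T_j'\mid j\ge i\rangle=\langle T_j\mid j\ge i\rangle$. This proves the last assertion.

Let $p$ be the indicator function of an initial segment $I_0$. For $i\in I_0$, replace $T_i$ by the cone of its minimal left approximation by the $T_j$ with $j\notin I_0$. This mutation is a family \cite[\S2]{AI12}, and it is a $(<,p)$-tilt. Right mutation treats $-p$. These functions span $\Z^I$, so all tilts exist.

For uniqueness, suppose that the $T_j'$ with $j>i$ are known. By silting reduction \cite[Theorem~3.7]{IY18}, a silting subcategory of $\langle T_j\mid j\ge i\rangle$ containing them is determined by its image modulo $\langle T_j\mid j>i\rangle$. This determines $T_i'$.
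\end{proof}

A \emph{word} $\omega$ is a finite sequence of pairs $(<,p)$. We write $T^\omega$ for the result of applying its tilts from left to right. Tilts commute with triangle equivalences.

Suppose that $T=(P_i)$ consists of projective modules. A family of complexes $T'$ is its $(<,p)$-tilt if each minimal complex $T_i'$ consists of one copy of $P_i$ in degree $-p(i)$ and of modules $P_j$ with $j>i$.

\subsection{Wreath products of Brauer lines}

Let $B_{e,m}$ be the Brauer tree algebra over $k$ of a line with edges $0,\dots,e-1$, whose exceptional vertex has multiplicity $m$ and is the outer end of edge $0$. For $e\le e'$, it is the idempotent truncation of $B_{e',m}$ at the first $e$ edges. Assume $\ell\nmid e$ and $w<\ell$. The indecomposable projective modules of $B_{e,m}\wr\fS_w$ form a family $P=(P^\nu)$ indexed by the $e$-multipartitions of $w$.

\begin{proposition}\label{prop:stable}
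For each word $\omega$, the matrix expressing the classes of $P^\omega$ in terms of those of $P$ is independent of $m$ for large $m$.
\end{proposition}

\begin{proof}
\textbf{Step 1: a model for all $m$.}
Let $K_m$ be the dg algebra $k[[x]][\theta]\rtimes\Z/e$. Here $\theta$ has degree $-1$ and square zero, the group scales $x$ and $\theta$ by the same faithful character, and $\partial\theta=x^{em+1}$. For $m=\infty$ put $\partial=0$. Number the indecomposable summands $Q_j$ of $K_m$ so that $x$ gives maps $Q_{j-1}\to Q_j$. Put $V_0=Q_0$, and for $0<j<e$ put $V_j=(Q_{j-1}\to Q_j)$ with $Q_j$ in degree $j$. Let $\widetilde B_m$ be the dg endomorphism algebra of $\bigoplus V_j$.

For finite $m$, the algebra $K_m$ is quasi-isomorphic to a Brauer star algebra, and $\bigoplus V_j$ is the usual tilting complex from the star to the line. So $H^*(\widetilde B_m)=B_{e,m}$. For $m=\infty$ a direct computation gives the following. For $j\ge1$, the cohomology of $\Hom(V_j,V_j)$ has dimension two, and that of $\Hom(V_{j-1},V_j)$ and of $\Hom(V_j,V_{j-1})$ has dimension one, all in degree $0$. The complex $\Hom(V_0,V_0)$ lives in degrees $-1$ and $0$, with $H^0=k[[x^e]]$. The other complexes are acyclic. Hence $(V_j)$ is a family for $m=\infty$ as well.

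Let $A_m$ be the completed wreath product $\widetilde B_m\wr\fS_w$. It is finite over $Z=k[[x_1^e,\dots,x_w^e]]^{\fS_w}$, whose maximal ideal we call $\fm$. The graded algebra $A_m$ does not depend on $m$, and its differential converges $\fm$-adically to that of $A_\infty$. Primitive idempotents of $k^e\wr\fS_w$ define the family $P$ for all $m\le\infty$.

\smallskip\noindent\textbf{Step 2: small perturbations.}
Let $(C,\partial)$ be a bounded complex of finite $Z$-modules which is exact in positive degrees. By Artin--Rees there is an $s$ such that $\partial C\cap\fm^{t+s}C\subset\partial(\fm^tC)$ for all $t$. Let $\partial'$ be a differential congruent to $\partial$ modulo $\fm^N$, where $N>s$. We claim that $(C,\partial')$ is exact in positive degrees, and that a $0$-cocycle for either differential is congruent modulo $\fm^{N-s}$ to a cocycle for the other.

Let $z\in\fm^tC$ with $\partial'z=0$. Then $\partial z=\partial y$ for some $y\in\fm^{t+N-s}C$, so $z-y$ is a $\partial$-cocycle. If $z$ has positive degree, then $z-y=\partial u$ with $u\in\fm^{t-s}C$, and $z-\partial'u\in\fm^{t+N-s}C$. Iterating, we get $z\in\partial'(\fm^{t-s}C)$. Finally, if $z_0$ is a $\partial$-cocycle of degree $0$, apply this to $z=\partial'z_0\in\fm^NC$. The claim follows.

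\smallskip\noindent\textbf{Step 3: lifting the mutations.}
Write $\omega$ as a sequence of mutations and perform them over $A_\infty$. We show by induction that, for large $m$, the family at each stage over $A_m$ is given by the same graded modules as over $A_\infty$, with convergent differentials. This proves the proposition.

A mutation replaces objects by cones, possibly shifted, of maps between sums of members of the current family. By Step~2 these maps lift to $A_m$, and the lifts can be chosen to converge. Their cones are small perturbations of the cones over $A_\infty$. By Step~2 again, the new collection has no positive extensions. It has the shape required of a tilt, so it remains to show that its members are indecomposable.

Let $C$ be the endomorphism complex of one member, and let $\epsilon\in H^0(C,\partial')$ be idempotent. By Step~2, its image in $H^0(C/\fm C)$ lies in the image of the local ring $H^0(C,\partial)$. So this image is $0$ or $1$, and after replacing $\epsilon$ by $1-\epsilon$ we may assume it is $0$. Then $\epsilon$ has a representative in $\fm C$. Taking powers gives representatives in every $\fm^tC$, so $\epsilon=0$ by Artin--Rees.
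\end{proof}

\section{Categorical actions and blocks at linear primes}\label{sec:linear}

\subsection{Basic definitions}

In this section $q$ is odd, and $G$ belongs to one of three towers.
\begin{itemize}
\item $G=\GL_n(q)$. Let $f$ be the order of $q$ modulo $\ell$, and put $Q=q$ and $e=f$.
\item $G=\GU_n(q)$, where $q$ has odd order $f$. Put $Q=q^2$ and $e=2f$.
\item $G=\SO_{2n+1}(q)$, where $q$ has odd order $f$. Put $Q=q$ and $e=2f$. Here we replace a symbol $(X,Y)$ by the $\beta$-set $2X\cup(2Y+1)$.
\end{itemize}
The \emph{depth} of $q$ is the $\ell$-adic valuation $v$ of $q^f-1$. Put $m=(\ell^v-1)/e$.

We recall the results of Fong and Srinivasan \cite{FS82,FS89,FS90}. In each case the unipotent characters of a block are labelled by the set $\sB$ of partitions with a given $e$-core and a given $e$-weight $w$. We draw $\beta$-sets on an abacus, with beads in all negative positions. In the first case all positions have one \emph{color}. In the other two, the even and the odd positions form two colors. Each color is an abacus with $f$ runners. Harish-Chandra induction from a factor $\GL_j(Q)$ is given by the Littlewood--Richardson rule on the partition or bipartition formed by the colors. A block of weight one has a Brauer tree with one branch of $f$ edges for each color. The branches start at the exceptional vertex, which has multiplicity $m$.

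We always assume $1\le w<\ell$. Let $P_\sB=(P_\beta)_{\beta\in\sB}$ be the family of indecomposable projective $kG$-modules of the block. For a perfect complex $T$, its \emph{character} $[T]\in\Z\sB$ is the unipotent part of the alternating sum of the ordinary characters of its terms. Thus the $[P_\beta]$ are the columns of the decomposition matrix. For $\GL_n$, the character $[P_\beta]$ involves only labels which dominate $\beta$.

\subsection{Rickard complexes}

Suppose $f>1$. Two cyclically adjacent runners of one color give an $\mathfrak{sl}_2$-categorification $(E,F)$ on the tower \cite{CR08,DVV17,DVV19}; see also \cite{HLS26}. On characters, $F$ moves a bead from the first runner to the second in all possible ways, and $E$ moves one back.

Let $\sB'$ be obtained from $\sB$ by exchanging the two runners, where $\sB'$ is $s>0$ steps higher in the tower. The Rickard complex $\Theta$, with $F^{(s+j)}E^{(j)}$ in degree $-j$, is a derived equivalence from $\sB$ to $\sB'$ \cite[Theorem~6.4]{CR08}. For $\beta\in\sB'$ put
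\[
\pi(\beta)=\max\{j\mid [P_\beta]\text{ lies in the image of }E^j\text{ over }\mathbb Q\}.
\]
The kernel of $F^j$ is spanned by classes of simple modules \cite[Proposition~5.20]{CR08}. So $\pi(\beta)$ is also the largest $j$ for which $F^j$ does not kill the head of $P_\beta$. The equivalence $\Theta$ is perverse with respect to $\pi$ \cite{CR17,HLLY23}. In terms of projective modules, there is a bijection $\alpha\mapsto\beta$ from $\sB$ to $\sB'$ such that the minimal complex of $\Theta P_\alpha$ consists of $P_\beta[\pi(\beta)]$ and of modules with larger $\pi$. Thus, after reindexing, $\Theta P_\sB$ is the $(<,\pi)$-tilt of $P_{\sB'}$, for any order in which $\pi$ increases.

\begin{lemma}\label{lem:step}
The characters of all $P_\sB^\omega$ are determined by the characters of all $P_{\sB'}^\omega$ and the matrices of $E$ and $F$ on unipotent characters.
\end{lemma}

\begin{proof}
The characters of $P_{\sB'}$ determine $\pi$. The operator $[\Theta]$ is a polynomial in $E$ and $F$. Applying its inverse to the characters of $P_{\sB'}^{(<,\pi),\omega}$ gives the characters of the tilts of $P_\sB$, up to the reindexing. The reindexing is read off from the empty word. Indeed, a unitriangular matrix has only one nonzero term in its determinant.
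\end{proof}

\subsection{RoCK blocks}

Call $\sB$ \emph{RoCK} if each color of its core has an abacus display in which every runner has at least $w$ more beads than its left neighbor. The \emph{height} $h(v)$ of a runner $v$ is the number of runners of its color to its right. Let $v^-$ be the runner of the same color with height $h(v)-1$. Let $B$ be the Brauer tree algebra of the weight one block with this core. Its edge $v$ joins the vertices $v$ and $v^-$, where $v^-$ means the exceptional vertex if $h(v)=0$.

Take an alphabet $\mathsf x_v$ for each runner, and put $\mathsf x_{v^-}=0$ if $h(v)=0$. Identify the product of Schur functions $\prod_vs_{\lambda^v}[\mathsf x_v]$ with the member of $\sB$ whose runner $v$ carries $\lambda^v$ if $h(v)$ is even, and the transpose of $\lambda^v$ if $h(v)$ is odd.

The Morita equivalence below is due to Turner and Miyachi for $\GL_n$, and to Livesey in the other cases \cite{Tur02,Liv15}. We need its effect on labels, so we include the argument, which goes back to \cite{CK02}.

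\begin{proposition}\label{prop:rock}
A RoCK block of $kG$ is Morita equivalent to $B\wr\fS_w$, in such a way that
\[
[P^\nu]=\prod_vs_{\nu^v}[\mathsf x_v+\mathsf x_{v^-}].
\]
\end{proposition}

\begin{proof}
For $0\le j\le w$, let $b_j$ be the block idempotent with the given core and weight $j$, and let $G_j$ be its group. Put $H=\GL_f(Q)$. In the first tower put $\widehat H=H$. In the others let $\widehat H=H.2$ be the stabilizer of an unordered pair of complementary Lagrangians in a hyperbolic space of dimension $2f$. We have subgroups
\[
L_j=G_0\times H^j\ \trianglelefteq\ N_j=G_0\times(\widehat H\wr\fS_j)\ \le\ G_j.
\]
In the orthogonal case, determinants are corrected by the scalar $-1$ on the space of $G_0$. Let $c_j$ be the product of $b_0$ with the principal block idempotent of $H^j$. A Sylow $\ell$-subgroup $D$ of $H^w$ is a defect group of $b_w$. Moreover $C_G(D)\le L_w$ and $N_G(D)\le N_w$, and $\mathrm{Br}_D(b_w)=\mathrm{Br}_D(c_w)$ is a single block of $C_G(D)$ \cite{FS82,FS89}.

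\smallskip\noindent\textbf{Step 1: the equivalence.}
Let $M_w$ be the Green correspondent, for $G\times N_w$, of the bimodule $\cO Gb_w$. It is a progenerator for $\cO Gb_w$ on the left and for $\cO N_wc_w$ on the right. It has vertex $\Delta D$ and Brauer quotient $kC_G(D)\mathrm{Br}_D(b_w)$. The index $|N_w:L_w|$ is prime to $\ell$, so the summands of its restriction to $G\times L_w$ are conjugate and all have vertex $\Delta D$. The Brauer quotient is indecomposable over $C_G(D)\times C_G(D)$, so there is only one summand.

Let $M_w'$ be obtained from the tensor product of $M_{w-1}$ with the principal block of $\cO H$ by Harish-Chandra induction from $G_{w-1}\times H$, followed by $b_w$. It is an $\ell$-permutation module for $G\times(N_{w-1}\times H)$. The group $D$ centralizes no nontrivial element of the unipotent radical, so $M_w'$ has the same Brauer quotient at $\Delta D$ as $M_w$. By \cite{Bro85}, the restriction of $M_w$ is a summand of $M_w'$. We show by induction that they are equal.

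By induction, the restriction of $M'_w$ to $G\times L_w$ gives the iterated Harish-Chandra induction $\mathcal I$ through $b_1,\dots,b_w$. Let $\eta_h$ be the unipotent character of $H$ labelled by the hook $(f-h,1^h)$. By \cite[Lemma~4]{CK02}, applied to each color, one step of $\mathcal I$ with $\eta_h$ adds a box, in all possible ways, on a runner of height $h$. The wreath products $\widehat H\wr\fS_j$ have the same branching rule. Hence $\mathcal I^*\mathcal I=\Res^{N_w}_{L_w}\Ind_{L_w}^{N_w}$ on the unipotent characters of $c_w$. These span the Brauer characters. Applying the identity to $kL_wc_w$, we see that $\End_G(M_w')$ and $\cO N_wc_w$ have equal rank.

The action map from $\cO N_wc_w$ to $\End_G(M_w)^{\mathrm{op}}$ is injective modulo $\ell$. Comparing ranks shows that it is bijective and that $M_w$ restricts to $M_w'$. So $M_w$ is a Morita equivalence. The case $w=1$ identifies the principal block of $k\widehat H$ with $B$, up to Morita equivalence.

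\smallskip\noindent\textbf{Step 2: the labels.}
Use $M_1$ to label the extensions to $\widehat H$ of the $\eta_h$ by runners, and call them $\eta_v$. By Step~1, the bijections of unipotent labels given by the $M_j$ are compatible with removing a box. A multipartition of $j\ge2$ is determined by its box removals, except that $(2)$ and $(1^2)$ on the same runner have the same removal. So all these bijections transpose the components in one fixed set $\mathcal J$ of runners. It suffices to find $\mathcal J$ when $w=2$.

For a character $\eta$ of $\widehat H$, let $\delta\eta$ be the difference between the natural extension of $\eta\boxtimes\eta$ to $\widehat H\wr\fS_2$ and its sign twist. The map $\delta$ is additive and respects equality on $\ell$-regular classes, which we denote by $\equiv$. Let $\psi$ be an exceptional character of the principal block of $H$. Then $\psi\equiv\sum_h(-1)^h\eta_h$. Hence the irreducible character $\widehat\psi=\Ind_H^{\widehat H}\psi$ satisfies
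\[
\delta\widehat\psi\equiv\sum_v(-1)^{h(v)}\delta\eta_v.
\]
The Harish-Chandra induction of $\psi\boxtimes\psi$ to $\GL_{2f}(Q)$ has two constituents $\psi_\pm$. Together with the core character, they induce irreducibly to the two constituents of $\mathcal I(\psi\boxtimes\psi)$. So $M_2$ sends $\delta\widehat\psi$ to the induction of $\pm(\psi_+-\psi_-)$. Now $\psi_+-\psi_-\equiv\pm R_T(1)$ for a Coxeter torus $T$. By the Murnaghan--Nakayama rule,
\[
M_2(\delta\widehat\psi)\equiv\pm\sum_v\bigl(\chi_{(2)\text{ on }v}-\chi_{(1^2)\text{ on }v}\bigr),
\]
since the two rim hooks have leg lengths $2h(v)$ and $2h(v)+1$. Unipotent characters are linearly independent on $\ell$-regular classes. So $\mathcal J$ is the set of runners of odd height, or its complement. After twisting by the sign of $\fS_w$ we may assume the former. The stated formula is then the usual character of $P^\nu$ for a wreath product.
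\end{proof}

\subsection{Two comparisons}

For one color of a core, let $t_0<\dots<t_{f-1}$ be the first vacant positions on its runners. The point $(t_j/f)$ lies in a dominant alcove of the arrangement $x_i-x_j\in\Z$. Crossing a wall exchanges two adjacent runners. Take a minimal gallery to the alcove of $t_j=j(1+Nf)$, with $N$ large. This gives a chain of exchanges which ends at a RoCK core, and along which no number $\lfloor(t_i-t_j)/f\rfloor$ with $i>j$ decreases. We call it a \emph{rising chain}.

\begin{proposition}\label{prop:SOGU}
Let $q$ have odd order modulo $\ell$. Take blocks of $\SO_{2n+1}(q)$ and $\GU_{n'}(q)$ with the same set of labels $\sB$. For every word $\omega$, the characters of $P_\sB^\omega$ are the same for the two groups.
\end{proposition}

\begin{proof}
For RoCK blocks this follows from Proposition~\ref{prop:rock}, since the Brauer trees agree. In general, use a rising chain for each color and descend by Lemma~\ref{lem:step}.
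\end{proof}

From now on, $\sB$ denotes a set of all partitions with a given $e$-core and weight $w$, represented by $\beta$-sets of one size $r$. In particular all its partitions have at most $r$ parts. Let $b_0\ge0$ be the least position which is vacant in some member of $\sB$.

\begin{definition}
An \emph{enlargement} of $\sB$ is a pair $(c,J)$, where $c\in\Z_{>0}^e$ and $J\subset[0,\iota_c(b_0))$ is disjoint from the image of $\iota_c$. We require that $b-|c|\in J$ whenever $b\in J$ and $b\ge|c|$. Put $\beta^+=\iota_c(\beta)\cup J$ and $\sB^+=\{\beta^+\mid\beta\in\sB\}$.
\end{definition}

On the abacus with $|c|$ runners, call the runners in the image of $\iota_c$ \emph{active} and the others \emph{inert}. The set $\sB^+$ lies in one block of weight $w$. It consists of the members of that block whose inert runners carry empty partitions. It has the following property:
\begin{equation}\label{eq:inert}
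\text{in every member, each vacant active position exceeds each inert bead.}
\end{equation}

Property \eqref{eq:inert} implies that $\sB^+$ is closed upwards under dominance in its block. To see this, count beads from the bottom up to the highest inert bead of the core. In a member of $\sB^+$, these beads sit where they do in the core. Any other partition of the block contains the core, so its corresponding beads are no lower. If it dominates a member of $\sB^+$, their sum is no larger. Hence they are in the same places.

\begin{proposition}\label{prop:runner}
Regard $\sB$ as a block of a general linear group over $\mathbb F_q$, where $q$ has order $e$. Regard $\sB^+$ as a subset of a block over $\mathbb F_{q^+}$, where $q^+$ has order $|c|$. Let $\omega$ be a word on $\sB$. If the depths of $q$ and $q^+$ are large, then the characters of $P_\sB^\omega$ and $P_{\sB^+}^\omega$ correspond under $\beta\mapsto\beta^+$, and they do not depend on $q$ and $q^+$.
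\end{proposition}

\begin{proof}
Take a rising chain for the larger block, and carry the subset $\sB^+$ along it. Property \eqref{eq:inert} says that $\lfloor(t_i-t_j)/|c|\rfloor\ge w-1$ for all active $i$ and inert $j$, so it persists. Deleting the inert runners gives a chain for $\sB$, in which the exchanges involving an inert runner do nothing.

Both chains end at RoCK blocks, where the active runners are those of height less than $e$. By Proposition~\ref{prop:rock}, the two families there are the projective modules of $B_{e,m}\wr\fS_w$ and $B_{e,m^+}\wr\fS_w$, and they have the same characters. So the assertion at the end of the chain is Proposition~\ref{prop:stable}.

Now consider one exchange, with Rickard complex $\Theta$. Since $\sB^+$ is closed upwards, the characters of $P_{\sB^+}$ lie in $\Z\sB^+$.

If an inert runner is involved, then $E$ kills $\Z\sB^+$, by \eqref{eq:inert} or because both runners carry empty partitions. Hence $\Theta$ acts on $P_{\sB^+}$ as the exact functor $F^{(s)}$, and on characters it exchanges the two runners. This identifies the two consecutive families, together with the characters of their tilts.

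If both runners are active, the $\beta$-sets with the given inert runners span an $\mathfrak{sl}_2$-summand of the character group. Deleting the inert runners identifies its operators $E,F$ with those of the smaller abacus. All terms of $\Theta P_{\beta^+}$ have characters in this summand. So their indecomposable summands are labelled by the next subset in the chain. Hence $\Theta P_{\sB^+}$ is the $(<,\pi)$-tilt of the next subfamily, and $\pi$ can be computed inside the summand. The proof of Lemma~\ref{lem:step} now applies to the subfamilies. For large depth the function $\pi$ is fixed, and is the same on both sides, by the induction hypothesis for the empty word. Descending induction along the chain finishes the proof.
\end{proof}

\section{Ennola duality as a perverse tilt}\label{sec:ennola}

\subsection{Statement}

Let $q,q'$ be odd prime powers, and let $(G,G')$ be $(\GL_n(q),\GU_n(q'))$ or $(\SO_{2n+1}(q),\SO_{2n+1}(q'))$. Let $W$ be the Weyl group and $w_0$ its longest element. Write $R_y$ for the Deligne--Lusztig character attached to $y\in W$ and the trivial character.

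We use the following facts from \cite{Lus84} and \cite[Chapter~4]{GM20}. The families of unipotent characters correspond to two-sided cells of $W$. To avoid a clash of terms, we call them \emph{cells} too. Order them so that the Steinberg character is highest. Let $a(\chi)$ be Lusztig's $a$-invariant of the Alvis--Curtis dual of $\chi$. It is constant on cells and strictly decreases as the cell rises. Up to additive constants,
\begin{equation}\label{eq:a}
a(\chi_\beta)=\sum_i(i-1)\beta_i,\qquad a(\chi_\Lambda)=\sum_i(i-1)z_i,
\end{equation}
where $z_1\ge z_2\ge\cdots$ are the entries of $\Lambda$. In type $A$ the cells are single partitions, ordered by dominance.

Put $\beta^*=\beta$, and let $\Lambda^*$ be obtained from $\Lambda$ by moving each odd entry to the other row. With suitable signs, $\chi\mapsto\chi^*$ sends $R_y$ to $R_{yw_0}$. This is Ennola duality. It is the only such signed bijection, because the unipotent characters of these groups are determined by their multiplicities in the $R_y$.

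\begin{theorem}\label{thm:ennola}
Let $\ell$ be large in terms of $W$, and let $q'$ be sufficiently close to $-q$ in $\Z_\ell$. There are two equivalences $\cE_\pm$ from the perfect complexes over the unipotent blocks of $kG'$ to those of $kG$, with the following properties.
\begin{enumerate}
\item On characters, both send $\chi^*$ to $(-1)^{a(\chi)}\chi$.
\item The minimal complex of $\cE_\pm(P_{\chi^*})$ consists of $P_\chi[\pm a(\chi)]$ and of modules $P_\psi$ with $\psi$ in a strictly higher cell.
\end{enumerate}
\end{theorem}

\subsection{The trace model}

Let $R$ be the completed group algebra over $\Z_\ell$ of the $\ell$-adic cocharacter lattice. Soergel bimodules are the sums of summands of tensor products of the bimodules $R\otimes_{R^s}R$. Let $\mathcal H$ be the monoidal stable $\infty$-category of bounded complexes of Soergel bimodules, and let $\Delta_y\in\mathcal H$ be the Rouquier complex of $y\in W$. Fix a sum $\mathbb B$ of Bott--Samelson bimodules which generates the Soergel bimodules additively.

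Let $t\in\Z_\ell^\times$, and let $\sigma$ be an automorphism of the based root datum. Then $\phi=t\sigma$ acts on $R$ and on $\mathcal H$. Let $\mathcal C(\phi)$ be the category of compact objects in the $\phi$-twisted categorical trace. It receives a functor $\tr_\phi$ from $\mathcal H$. We use two results of Eteve \cite{Ete24,Ete26a}; see also \cite[\S2]{Ete26b}. They build on work of Bezrukavnikov--Riche, and the trace description is also due to Zhu and to Gaitsgory--Rozenblyum--Varshavsky.
\begin{enumerate}
\item[(T1)] For $t=q$, the category $\mathcal C(\phi)$ is that of perfect complexes over the unipotent $\Z_\ell$-blocks of the corresponding finite group. The object $\tr_\phi(B)$ is a projective module for every Soergel bimodule $B$. The character of $\tr_\phi(\Delta_y)$ is $(-1)^{l(y)}R_y$.
\item[(T2)] The object $\tr_\phi(\mathbb B)$ generates $\mathcal C(\phi)$. For $t=\pm q$, its derived endomorphism algebra $A(\phi)$ is concentrated in degree $0$, and is finite and free over $\Z_\ell$.
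\end{enumerate}
In \cite{Ete26a}, the second part of (T2) is proved under a condition (Fin), which is verified for $t=q$. That condition depends only on the coset $W\phi$. For $t=-q$ this is the coset of the Ennola dual group at $q$, so the condition holds.

\begin{lemma}\label{lem:local}
Let $\phi=-q\sigma$, and suppose that $\mathbb Q_\ell\otimes A(\phi)$ is semisimple. If $q'$ is close to $-q$ and $\phi'=q'\sigma$, there is an equivalence $\mathcal C(\phi')\simeq\mathcal C(\phi)$ which sends $\tr_{\phi'}(B)$ to $\tr_\phi(B)$ for every Soergel bimodule $B$.
\end{lemma}

\begin{proof}
The twist of $\mathbb B$ by $-q$ or $q'$ is canonically $\mathbb B$, and we may take $\mathbb B$ to be $\sigma$-stable. In degree zero, the bar complex presents $A(\phi)$ as the ordinary horizontal trace. It is the quotient of $\End(\mathbb B\otimes\mathbb B)$ by the relations
\[
g\circ(h\otimes1)=(1\otimes\phi(h))\circ g,\qquad h\in\End(\mathbb B).
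\]
The product is given by composition and by $\phi$, using a fixed realization of $\mathbb B\otimes\mathbb B$ as a summand of a sum of copies of $\mathbb B$. These formulas involve finitely many finite $R^W$-modules. Let $\mathfrak n$ be the maximal ideal of $R^W$.

Given $N$, choose $s$ such that $\mathfrak n^s$ kills $A(\phi)/\ell^N$. If $q'$ is close to $-q$, then $\phi$ and $\phi'$ agree on all these modules modulo $\mathfrak n^{s+1}$. Hence $A(\phi')/(\ell^N,\mathfrak n^{s+1})\cong A(\phi)/\ell^N$. By Nakayama's lemma, $A(\phi')/\ell^N\cong A(\phi)/\ell^N$.

For an order in a separable algebra and $N$ large, such an isomorphism agrees modulo $\ell$ with an isomorphism of orders \cite{Hig59}. Idempotents which agree modulo $\ell$ are conjugate. So the resulting equivalence matches the traces of the summands of $\mathbb B$.
\end{proof}

\subsection{Cells and the half twist}

We need three facts about graded Soergel bimodules in characteristic zero.
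\begin{enumerate}
\item[(H1)] The indecomposable bimodule $B_x$ has the class of the Kazhdan--Lusztig element $C'_x$.
\item[(H2)] Conjugation by $\Delta_{w_0}$ preserves Soergel bimodules \cite{EH24}.
\item[(H3)] The minimal complex of $B_x\Delta_{w_0}^{\pm1}$ involves only the cell of $x$ and higher cells. Its terms in the cell of $x$ lie in degree $\pm\mathbf a(w_0x)$, where $\mathbf a$ is Lusztig's function on $W$.
\end{enumerate}
Statement (H3) is the exactness, up to shift, of the long intertwining functor on cell subquotients \cite[\S4]{BFO12}, written in terms of projective objects of category $\mathcal O$. For $\chi$ in the cell of $x$ we have $\mathbf a(w_0x)=a(\chi)$.

These facts involve finitely many decompositions and homotopy equivalences, so they hold over $\Z_\ell$ for large $\ell$. If $\ell\nmid|W|$, averaging identifies $R$ equivariantly with a completed symmetric algebra. Hence they hold in $\mathcal H$.

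\begin{lemma}\label{lem:cells}
For $G$ and for $G'$, each $P_\chi$ is a summand of $\tr(B_x)$ for some $x$ in the cell of $\chi$. The character of $\tr(B_x)$ involves only the cell of $x$ and higher cells. Moreover $[P_\chi]-\chi$ involves only cells higher than that of $\chi$.
\end{lemma}

\begin{proof}
By (T1) and (H1), the coefficient in $[\tr(B_x)]$ of the almost character of $V\in\mathrm{Irr}(W)$ is the trace of $C'_x$ on $V\otimes\mathrm{sgn}$, twisted by $\sigma$ in the unitary case. This gives the second assertion.

The $C_x'$ in one cell span the product of the corresponding matrix algebras, and $\chi$ has nonzero uniform projection. So $\chi$ occurs in $\tr(B_x)$ for some $x$ in its own cell. It then occurs in an indecomposable summand $P_\psi$, and $a(\psi)\le a(\chi)$ by the second assertion. By \cite[Theorem~A]{BDT20}, every constituent of $[P_\psi]$ other than $\psi$ has $a$-value smaller than $a(\psi)$. Hence $\psi=\chi$, and the last assertion follows as well.
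\end{proof}

\subsection{Proof of Theorem~\ref{thm:ennola}}

Put $\Delta=\Delta_{w_0}^{\mp1}$. The realization functor from $\mathcal H$ to the derived category of $R$-bimodules is monoidal. It sends $\Delta$ to the bimodule $R$ twisted by $w_0$, and it is bijective on degree zero morphisms between Soergel bimodules. By (H2), conjugation by $\Delta$ is therefore monoidally isomorphic, on Soergel bimodules, to twisting by the automorphism $w_0$ of $R$. Since $\mathcal H$ is the stable envelope of this additive category, the same holds on $\mathcal H$.

Composing an automorphism with an inner one does not change the associated $\mathcal H$-bimodule. We thus obtain an equivalence
\[
\mathcal C(w_0q)\simeq\mathcal C(q),\qquad \tr_{w_0q}(M)\longmapsto\tr_q(M\Delta).
\]
Now $w_0q=-q\sigma$, where $\sigma=-w_0$ is the automorphism which defines $G'$. The algebra $\mathbb Q_\ell\otimes A(-q\sigma)$ is derived equivalent to a semisimple algebra, so it is semisimple. Lemma~\ref{lem:local} gives an equivalence $\cE_\pm:\mathcal C(q'\sigma)\simeq\mathcal C(q)$ which sends $\tr(B)$ to $\tr(B\Delta)$. Extend scalars to $\cO$, and then to $K$ and $k$.

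For $\ell-1>|W|$, no nontrivial $\ell$-element of the dual group is conjugate to all generators of its cyclic group. So the unipotent characters are exactly the $K$-valued irreducible characters of the unipotent blocks. The equivalence over $K$ therefore induces a signed bijection of unipotent characters. By (T1) it sends $R_y$ to $(-1)^{l(w_0)}R_{yw_0}$. Hence it sends $\chi^*$ to $\pm\chi$.

By Lemma~\ref{lem:cells}, the complex $\cE_\pm(P_{\chi^*})$ is a summand of $\tr(B_x\Delta)$ for some $x$ in the cell of $\chi$. By (H3) and the same lemma, its minimal complex involves only this cell and higher ones, and its terms in this cell lie in degree $\mp a(\chi)$. The part of its character in this cell is $\pm\chi$. So there is exactly one such term, namely $P_\chi$, and the sign is $(-1)^{a(\chi)}$.\qed

\begin{remark}\label{rem:Sp}
For odd $\ell$, the adjoint groups of types $B_n$ and $C_n$ have the same data $R$, $W$ and $\phi$. By (T1), their unipotent blocks are Morita equivalent, compatibly with the $R_y$ and hence with the labels. Unipotent decomposition matrices in type $C$ do not depend on the isogeny type for odd $\ell$. So $\Sp_{2n}(q)$ has the decomposition numbers $\sS_d$.
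\end{remark}

\section{Application to decomposition numbers at unitary primes}\label{sec:proofs}

\subsection{Periodicity of the tilts}

Fix $\sB$. Blocks of weight zero need no argument, so let $w\ge1$. Each proof below uses finitely many enlargements. By the genericity theorem of \cite{Ete26a}, it is enough to work with one sufficiently large prime $\ell$, and with one prime power in each residue class. Choose $\ell\equiv1\pmod{2|c|}$ for all tuples $c$ used in enlargements. By Dirichlet's theorem, each nonzero residue class contains odd primes of arbitrarily large depth, and each $-q$ is a limit of odd primes.

For a word $\omega$ on $\sB$, let $\sD(\omega)$ be the matrix whose columns are the characters of $P_\sB^\omega$, for a general linear group of large depth. By Proposition~\ref{prop:runner}, it may be computed in any enlargement of $\sB$. Let $\lex$ be the lexicographic order on $\sB$. For $c\in\Z^e$ put
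\[
p_c(\beta)=\sum_i(i-1)\,\iota_c(\beta_i).
\]
This function is linear in $c$.

\begin{lemma}\label{lem:rules}
Let $(c,J)$ be an enlargement of $\sB$, and let $\omega$ be a word.
\begin{enumerate}
\item $\sD((\lex,p_c))_{\beta\beta'}=(-1)^{p_c(\beta)}\,\sU_{|c|}(\beta^+,\beta'^+)$.
\item $\sD((\lex,2p_c),\omega)=\sD(\omega)$.
\item Let $\prec$ be a total order such that $p_c(\beta)>p_c(\beta')$ implies $\beta\prec\beta'$. Then $\sD((\lex,p_c),\omega)=\sD((\prec,p_c),\omega)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Compute $\sD$ in the enlargement, and apply Theorem~\ref{thm:ennola} to its general linear group. The beads of $J$ lie below all beads which vary with $\beta$. So \eqref{eq:a} shows that $a(\chi_{\beta^+})-p_c(\beta)$ is constant. Shift $\cE_\pm$ to remove this constant.

The set $\sB^+$ is closed upwards under dominance. If $\beta'^+$ strictly dominates $\beta^+$, then $\beta'$ is lexicographically larger than $\beta$, and $p_c(\beta')<p_c(\beta)$. Therefore $\cE_\pm$ sends the projective modules of the unitary group labelled by $\sB^+$ to the $(\lex,\pm p_c)$-tilt of $P_{\sB^+}$. This family is also the $(\prec,\pm p_c)$-tilt. Statements (1) and (3) follow.

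The autoequivalence $\cE_+\cE_-^{-1}$ sends the $(\lex,-p_c)$-tilt to the $(\lex,p_c)$-tilt. By Lemma~\ref{lem:tilt}, it sends $P_{\sB^+}$ to its $(\lex,2p_c)$-tilt. It commutes with $\omega$ and acts trivially on characters, which proves (2).
\end{proof}

\begin{proposition}\label{prop:period}
For each word $\omega$, the matrix $\sD((\lex,p_b),\omega)$ depends only on the class of $b\in\Z^e$ modulo $2$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:tilt} and~\ref{lem:rules}(2), the matrix is unchanged when $b$ is replaced by $b+2c$ with $c$ positive. The tuple $\one$ and its sums with the standard basis vectors generate $\Z^e$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}

Let $(c,J)$ be any enlargement with all $c_j$ odd. Then $p_c\equiv p_{\one}\pmod2$. Apply Lemma~\ref{lem:rules}(1) to $(c,J)$ and to $(\one,\emptyset)$. Proposition~\ref{prop:period} gives
\begin{equation}\label{eq:general}
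\sU_e(\beta,\beta')=\sU_{|c|}(\beta^+,\beta'^+).
\end{equation}
The theorem is the case $J=\emptyset$.\qed

\subsection{Proof of Theorem~\ref{thmA}}

(1) Put $e=2f$. For a symbol $\Lambda$ with $\Lambda^*=(X^*,Y^*)$, put $\beta(\Lambda)=2X^*\cup(2Y^*+1)$. Ennola duality carries the given block to a block at a linear prime of order $f$. The symbols in that block, with a consistent choice of first row, form a set $\sB$ as in Section~\ref{sec:linear}. Here $r\ge2n+1$ ensures that they can all be written with $r$ entries. We have $|X|\equiv|X^*|+\sum X+\sum Y\pmod2$. So the parity hypothesis ensures that $\beta(\Lambda)$ and $\beta(\Lambda')$ lie in the same set $\sB$.

Let $u=(1,0,1,0,\dots,1,0)\in\Z^e$. Then $\iota_u(b)=\lfloor b/2\rfloor$. By \eqref{eq:a} and the definition of $\gamma$,
\begin{equation}\label{eq:dictionary}
a(\chi_\Lambda)=p_u(\beta(\Lambda))+\text{constant},
\qquad
\gamma(\Lambda)=\iota_{\one+u}(\beta(\Lambda)).
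\end{equation}
Order $\sB$ by decreasing $p_u$, then by decreasing $p_{\one}$, and break the remaining ties arbitrarily. Call this order $\prec$.

Choose $q$ of order $2f$ and large depth. Then choose $q_1$ close to $-q$, and $q_2$ close to $-q_1$. Thus $q_1$ has order $f$ and $q_2\equiv q\pmod\ell$. We pass through four groups:
\[
\GL(q),\qquad\GU(q_1),\qquad\SO(q_1),\qquad\SO(q_2).
\]
By Theorem~\ref{thm:ennola}, the projective family of the second is the $(\lex,p_{\one})$-tilt of that of the first. By Proposition~\ref{prop:SOGU}, all tilts for the second and third have the same characters. By Theorem~\ref{thm:ennola} again, the family of the fourth is the $(\prec,p_u)$-tilt of that of the third. Collecting the signs, we obtain
\begin{equation}\label{eq:SO}
\sD\bigl((\lex,p_{\one}),(\prec,p_u)\bigr)_{\beta\beta'}
=(-1)^{p_{\one+u}(\beta)}\,\sS_{2f}(\Lambda,\Lambda'),
\end{equation}
where $\beta=\beta(\Lambda)$ and $\beta'=\beta(\Lambda')$.

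The two tilts in \eqref{eq:SO} use different orders, so they cannot yet be combined. Let $c=\one+Nu$, with $N$ even and larger than the variation of $p_{\one}$ on $\sB$. Then both $c$ and $c+u$ satisfy the hypothesis of Lemma~\ref{lem:rules}(3) for $\prec$. Therefore
\begin{align*}
\sD\bigl((\lex,p_{\one}),(\prec,p_u)\bigr)
&=\sD\bigl((\lex,p_c),(\prec,p_u)\bigr)&&\text{by Proposition~\ref{prop:period}}\\
&=\sD\bigl((\prec,p_c),(\prec,p_u)\bigr)&&\text{by Lemma~\ref{lem:rules}(3)}\\
&=\sD\bigl((\prec,p_{c+u})\bigr)&&\text{by Lemma~\ref{lem:tilt}}\\
&=\sD\bigl((\lex,p_{c+u})\bigr)&&\text{by Lemma~\ref{lem:rules}(3)}\\
&=\sD\bigl((\lex,p_{\one+u})\bigr)&&\text{by Proposition~\ref{prop:period}.}
\end{align*}
Since $|\one+u|=3f$, Lemma~\ref{lem:rules}(1) and \eqref{eq:dictionary} show that the $(\beta,\beta')$ entry of the last matrix is
\[
(-1)^{p_{\one+u}(\beta)}\,\sU_{3f}\bigl(\gamma(\Lambda),\gamma(\Lambda')\bigr).
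\]
Comparison with \eqref{eq:SO} proves (1).

\smallskip
(2) We have $\Lambda_\beta^*=(\beta,\emptyset)$. So $\Lambda_\beta$ and $\Lambda_{\beta'}$ lie in the same block for $d=2f$, and they satisfy the parity hypothesis of (1). Shift both symbols $s$ times, with $s$ even and large enough for (1) to apply. The set $\widetilde\beta=(\beta+s)\cup\{0,\dots,s-1\}$ represents the same partition as $\beta$. The map $\gamma$ sends the shift of $\Lambda_\beta$ to
\[
3\widetilde\beta\cup J,\qquad J=\{3z+1\mid0\le z<s\},
\]
and likewise for $\beta'$. This is the enlargement $((3,\dots,3),J)$ of the $f$-block of $\widetilde\beta$. Part (1) and \eqref{eq:general} give
\[
\sS_{2f}(\Lambda_\beta,\Lambda_{\beta'})
=\sU_{3f}(3\widetilde\beta\cup J,\ 3\widetilde\beta'\cup J)
=\sU_f(\beta,\beta').
\]
This proves (2).\qed

\end{document}
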